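\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title{Multipliers of plane polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Hd}{\mathcal{H}_{\mathbf{d}}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
We show that a polynomial automorphism of $\CC^2$ of dynamical degree $d\geq 2$ is determined, up to finitely many conjugacy classes, by the multipliers of its cycles of period at most four. In fact, these multipliers define a finite morphism on each space of compositions of H\'enon maps, over $\ZZ[1/d!]$. We also show that the Lyapunov exponent is commensurate with the logarithmic size of the coefficients throughout the parameter space, and hence that every stable algebraic family is trivial. This removes the hypothesis on the Jacobians of the individual factors from results of Cantat and Dujardin, and answers a question of theirs.
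\end{abstract}

\maketitle

\section{Introduction}

A polynomial automorphism of $\CC^2$ is \emph{loxodromic} if the degrees of its iterates grow exponentially. By a theorem of Friedland and Milnor~\cite{fm}, every such automorphism is conjugate to a composition of H\'enon maps
\begin{equation}\label{eq:normal}
f=h_k\circ\cdots\circ h_1,\qquad h_i(x,y)=(y,\,p_i(y)-a_ix),\qquad p_i(y)=y^{d_i}+\sum_{j=0}^{d_i-2}c_{ij}y^j,
\end{equation}
with $d_i\geq 2$ and $a_i\neq 0$. We call $\mathbf{d}=(d_1,\dots,d_k)$ the \emph{multidegree} and $(a_1,\dots,a_k)$ the \emph{multi-Jacobian}. The dynamical degree is $d=d_1\cdots d_k$, and the Jacobian is $J=a_1\cdots a_k$. The maps~\eqref{eq:normal} are parametrized by $\Hd=\operatorname{Spec}\ZZ[a_i^{\pm1},c_{ij}]$. The \emph{multipliers} at a point $P$ of period $n$ are the eigenvalues of $Df^n(P)$, and our subject is the extent to which they determine $f$.

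In one variable, McMullen~\cite{mcmullen} proved that the multipliers determine a rational function up to finitely many conjugacy classes, the flexible Latt\`es examples aside, and Huguin~\cite{huguin} proved that for polynomials the periods $1$ and $2$ suffice. Cantat and Dujardin~\cite{cd} recently established the analogue of McMullen's theorem for a single H\'enon map ($k=1$), and for compositions \emph{whose multi-Jacobian is prescribed}. They left open whether this last hypothesis is needed. The number of periods required in their theorems comes from a Noetherian argument, except when $k=1$ and $J\neq -1$, in which case they deduce from Huguin's work that two are enough.

Our first result dispenses with the multi-Jacobian, and bounds the period by an absolute constant. For $\ell\geq 1$ set
\[T_\ell(f;t)=\prod_{f^\ell(P)=P}\left(t-\tr Df^\ell(P)\right),\]
where the $d^\ell$ fixed points are counted with multiplicity.

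\begin{theorem}\label{th:four}
The polynomials $T_1,T_2,T_3,T_4$ determine a loxodromic automorphism of $\CC^2$ up to finitely many conjugacy classes, the number of which is bounded in terms of $d$.
\end{theorem}

Periods $1$ and $2$ would not do, since their multipliers are constant in the family $(x,y)\mapsto (y,(y^2-t^2)^2+x)$, as observed in~\cite{cd}. We do not know whether $T_4$ can be omitted.

Theorem~\ref{th:four} is a consequence of a more precise arithmetic statement. For $f\in\Hd(\overline{\QQ})$, let $h_{\mathrm{Weil}}(f)$ be the Weil height of the tuple $(a_i,c_{ij})$, and let $h_{\mathrm{Mult}}(f)$ be the largest height of a multiplier of a point of period at most $4$.

\begin{theorem}\label{th:finite}
The morphism
\[(J,T_1,T_2,T_3,T_4):\Hd\to \GG_m\times\AA^{d+d^2+d^3+d^4}\]
is finite over $\ZZ[1/d!]$. Moreover, there is a constant $c\geq 1$, depending only on $d$, such that for all $f\in\Hd(\overline{\QQ})$ we have
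\[c^{-1}h_{\mathrm{Weil}}(f)-c\leq h_{\mathrm{Mult}}(f)\leq c\,h_{\mathrm{Weil}}(f)+c.\]
\end{theorem}

In particular, the fibres are finite in every characteristic $p>d$. Some restriction on $p$ is necessary, as the derivative of $(y,y^{2p}+ty^p-x)$ is constant in characteristic $p$.

We next consider the complex dynamics. Let $\chi(f)$ be the positive Lyapunov exponent of the measure of maximal entropy of $f$, and set
\[\|f\|=\max_{i,j}\{1,|a_i|,|c_{ij}|\}.\]
Cantat and Dujardin compare $\chi(f)$ with the escape rates of the polynomials $p_i$, with constants depending on the multi-Jacobian, and ask whether a version of this comparison holds when only $J$ is fixed~\cite[\S1.5]{cd}. Once the $a_i$ are counted among the coefficients, nothing needs to be fixed at all.

\begin{theorem}\label{th:lyapunov}
There is a constant $c\geq 1$, depending only on $d$, such that for all $f\in\Hd(\CC)$ we have
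\[c^{-1}\left(1+\log\|f\|\right)\leq\chi(f)\leq c\left(1+\log\|f\|\right).\]
\end{theorem}

Let $\Lambda_n(f)$ be the multiset of unstable multipliers at the saddle points of exact period $n$. Following~\cite{cd}, we call a family \emph{stable} if some member has a set of saddle points, of positive upper density, which can be continued as saddles along every path in the family. Here positive upper density means that, for some $\epsilon>0$ and infinitely many $n$, the set contains at least $\epsilon d^n$ points of exact period $n$.

\begin{theorem}\label{th:stable}
Every stable family given by a morphism from an irreducible complex variety to $\Hd$ is constant. Furthermore, the sequence $(\Lambda_n)_{n\geq 1}$ determines a loxodromic automorphism of $\CC^2$ up to finitely many conjugacy classes.
\end{theorem}

\begin{theorem}\label{th:compact}
The set of $f\in\Hd(\CC)$ with connected Julia set, and with Jacobian in a given compact subset of $\CC^*$, is compact.
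\end{theorem}

Both statements are proved in~\cite{cd} for a fixed multi-Jacobian, and the first for $k=1$.

Our method comes from Ingram's work~\cite{ingram} on the correspondences $g(y)=f(x)$. He compares a dynamical quantity with the size of the coefficients one place at a time. The lower bound is obtained by selecting the dominant polynomial, and showing by means of the Nullstellensatz that one of its critical values is large enough to escape. An orbit of~\eqref{eq:normal} is a chain of variable-separated relations, and we rescale each variable in the chain separately. What dominates is then not necessarily a single $p_i$, but rather a polynomial built from a string of consecutive factors, and Lemmas~\ref{lem:tworoots} and~\ref{lem:nullstellensatz} supply the analogue of Ingram's algebraic lemma for it.

We borrow several other ideas. The count of simple preimages in Lemma~\ref{lem:simple} is an algebraic form of the two-islands lemma used by Huguin~\cite{huguin}; see also Favre's non-archimedean treatment~\cite{favre}. The branches of Section~\ref{sec:local} are a version of the crossed mappings of Hubbard and Oberste-Vorth~\cite{hov}. Building orbits from solutions of a degenerate recurrence is the idea of the anti-integrable limit~\cite{aa}, and non-archimedean horseshoes for quadratic H\'enon maps appear in~\cite{adp}. Finally, the relation between $\chi(f)$ and escaping critical points is due to Bedford and Smillie~\cite{bs3,bs5}, and also underlies~\cite{cd}.

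\section{Compositions of H\'enon maps}\label{sec:basics}

In this section we choose coordinates adapted to a given absolute value, and prove the algebraic lemmas needed later. Extend $p_n$, $a_n$, and $d_n$ to $k$-periodic sequences indexed by $\ZZ$. If $(x_0,x_1)$ are the coordinates on $\AA^2$, then the recurrence
\begin{equation}\label{eq:recurrence}
x_{n+1}+a_nx_{n-1}=p_n(x_n)
\end{equation}
defines polynomial functions $x_n$ for all $n\in\ZZ$. Any two consecutive ones form a system of coordinates, and $x_n\circ f=x_{n+k}$.

We recall that, over any ring, a system of equations
\begin{equation}\label{eq:monic}
z_i^{e_i}=(\text{a polynomial in }z_1,\dots,z_N\text{ of degree less than }e_i),\qquad 1\leq i\leq N,
\end{equation}
defines an algebra which is free of rank $e_1\cdots e_N$. The fixed points of $f^\ell$ are defined by~\eqref{eq:recurrence} with $n\in\ZZ/\ell k\ZZ$, which is a system of this kind. Thus $T_\ell$ is the characteristic polynomial of an endomorphism of a free module of rank $d^\ell$, and its coefficients lie in $\ZZ[a_i,c_{ij}]$.

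\begin{lemma}\label{lem:jacobian}
For $f\in\Hd(\CC)$, the number $1+J$ is a root of the derivative of $T_1(f;t)$.
\end{lemma}

\begin{proof}
At a fixed point we have $\det(I-Df)=1+J-\tr Df$. If some fixed point is multiple, then $1+J$ is therefore a multiple root of $T_1$. Suppose that they are all simple. The system~\eqref{eq:recurrence} with $n\in\ZZ/k\ZZ$ has no solutions at infinity, and its Jacobian determinant is $\det(I-Df)$, up to a sign depending only on $k$. Since $\sum(d_n-1)>0$, the Euler--Jacobi formula~\cite[Ch.~5]{gh} says that the reciprocals of this determinant, at the $d$ solutions, sum to zero. That sum is the value of $T_1'/T_1$ at $1+J$.
\end{proof}

For a polynomial $q$ over a valued field, $\|q\|$ denotes the largest absolute value of a coefficient. A polynomial is \emph{centred} if its roots sum to zero.

\begin{lemma}\label{lem:rescale}
Let $K$ be an algebraically closed field with an absolute value, and let $f\in\Hd(K)$. There is a $k$-periodic sequence $s_n\in K^*$ such that the functions $X_n=x_n/s_n$ satisfy
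\begin{equation}\label{eq:chain}
B_nX_{n+1}+C_nX_{n-1}=q_n(X_n),
\end{equation}
where $q_n$ is monic and centred of degree $d_n$, where $B_n,C_n\in K^*$, and where
\begin{equation}\label{eq:tight}
\max\left\{|B_n|,|C_n|,\|q_n(X)-X^{d_n}\|\right\}=1\qquad\text{for all }n.
\end{equation}
Furthermore, $C_1\cdots C_k=JB_1\cdots B_k$, and the quantity $\lambda(f)=-\log|B_1\cdots B_k|$ satisfies
\[\tfrac{1}{2}\log\|f\|\leq\lambda(f)\leq d\log\|f\|.\]
\end{lemma}

\begin{proof}
Any choice of $s_n$ gives~\eqref{eq:chain}, with
\[B_n=s_{n+1}s_n^{-d_n},\qquad C_n=a_ns_{n-1}s_n^{-d_n},\qquad q_n(X)=s_n^{-d_n}p_n(s_nX),\]
and the relation between the products follows. In terms of $\rho_n=\log|s_n|$, condition~\eqref{eq:tight} reads
\[\rho_n=\max\left\{\frac{\rho_{n+1}}{d_n},\ \frac{\rho_{n-1}+\log|a_n|}{d_n},\ \max_j\frac{\log|c_{nj}|}{d_n-j}\right\}.\]
The right-hand side is a $\frac12$-Lipschitz self-map of $\RR^k$ in the sup norm, so there is a unique solution $\rho$. Selecting a term which attains each maximum, we get $\rho=M\rho+b$, where $M$ is a rational matrix of norm at most $\frac12$ and $b$ has entries in the $\QQ$-vector space $\log|K^*|$. Hence $\rho_n\in\log|K^*|$, and the $s_n$ exist.

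Applying the displayed equation at the smallest and at the largest $\rho_n$ shows that $0\leq\rho_n\leq\log\|f\|$ for all $n$. It then also shows that $\log\|f\|\leq\max_n d_n\rho_n$. The inequalities follow, since $\lambda(f)=\sum_{n=1}^k(d_n-1)\rho_n$.
\end{proof}

From now on we use the coordinates $(X_0,X_1)$, in which $f=(X_k,X_{k+1})$. We think of $\lambda(f)$ as the local height of $f$.

For integers $m\leq r$, define polynomials in one variable $z$ by $Z_{m-1}=0$, $Z_m=z$,
\[Z_{n+1}=B_n^{-1}\left(q_n(Z_n)-C_nZ_{n-1}\right)\quad(m\leq n<r),\qquad P_{m,r}=q_r(Z_r)-C_rZ_{r-1}.\]
Thus $P_{m,r}(X_m)$ is what $B_rX_{r+1}$ would be if $C_m$ were zero. It has degree $d_m\cdots d_r$, and it depends only on $q_m,\dots,q_r$ and on the \emph{inner coefficients} $B_m,\dots,B_{r-1}$ and $C_{m+1},\dots,C_r$. In the next two lemmas the $q_n$ are arbitrary monic, centred polynomials of degrees $d_n$, and the inner coefficients are arbitrary and non-zero.

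\begin{lemma}\label{lem:tworoots}
Over an algebraically closed field of characteristic $0$ or $p>d$, the polynomial $P_{m,r}$ has at least two distinct roots, unless $r=m$ and $q_m(X)=X^{d_m}$.
\end{lemma}

\begin{proof}
If $r=m$, this holds because $q_m$ is centred. Suppose that $r>m$, and that $P_{m,r}$ has a single root $z_0$. Let $E=\deg Z_r$, and write $Z_r=L+R$, where $L$ is a constant multiple of $(z-z_0)^E$ and $\deg R<E$. Comparing leading coefficients gives $P_{m,r}=L^{d_r}$, and so
\[(L+R)^{d_r}-L^{d_r}=C_rZ_{r-1}-\left(q_r(Z_r)-Z_r^{d_r}\right).\]
Since $q_r$ is centred and $0<\deg Z_{r-1}<E$, the right side has degree less than $(d_r-1)E$. If $R\neq0$, the left side has degree $(d_r-1)E+\deg R$. Hence $R=0$, and $C_rZ_{r-1}$ is a polynomial in $Z_r$. This contradicts $0<\deg Z_{r-1}<E$.
\end{proof}

\begin{lemma}\label{lem:nullstellensatz}
There is a constant $N\geq 1$, depending only on $d_m,\dots,d_r$, with the following property. Suppose, over $\CC$, that $\|q_n\|\leq 1$ for all $n$, and that the inner coefficients have modulus in $[\delta,1]$, where $0<\delta\leq 1$. If $r=m$, suppose also that $\|q_m(X)-X^{d_m}\|=1$. Then $P_{m,r}$ has a critical value of modulus at least $\delta^N/N$.
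\end{lemma}

\begin{proof}
A complex polynomial of degree $D$ with $\nu$ distinct roots has exactly $D-\nu$ of its $D-1$ critical points among those roots. So by Lemma~\ref{lem:tworoots}, $P_{m,r}$ has a non-zero critical value. When $r=m$, the claim now follows by compactness.

When $r>m$, consider the $\CC$-algebra generated by indeterminate non-leading coefficients of the centred polynomials $q_n$, indeterminate inner coefficients, and the inverses of the latter. The leading coefficient of $P_{m,r}$ is a unit in this algebra, so the elementary symmetric functions $e_1,\dots,e_{D-1}$ of the critical values belong to it. They have no common zero, and the Nullstellensatz provides an identity $\sum g_ie_i=1$. Under our hypotheses each $|g_i|$ is at most a fixed multiple of a fixed power of $1/\delta$. Hence some $|e_i|$, and with it some critical value, is at least a fixed multiple of a fixed power of $\delta$.
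\end{proof}

\begin{lemma}\label{lem:simple}
Over an algebraically closed field of characteristic $0$ or $p>d$, let $G$ be a polynomial with $1\leq \deg G\leq d$, and let $\alpha_1\neq\alpha_2$. Then $(G-\alpha_1)(G-\alpha_2)$ has at least two simple roots.
\end{lemma}

\begin{proof}
Let $D=\deg G$. A root of multiplicity $e\geq2$ is a root of $G'\neq 0$ of multiplicity at least $e-1\geq e/2$. So the multiple roots account for at most $2(D-1)$ of the $2D$ roots.
\end{proof}

\section{Local heights}\label{sec:local}

Throughout this section $K$ is algebraically closed and complete with respect to a non-trivial non-archimedean absolute value, with ring of integers $\Ocal$ and residue characteristic $0$ or $p>d$. Reduction is denoted by a tilde. Our aim is the following estimate.

\begin{proposition}\label{prop:local}
Let $f\in\Hd(K)$ satisfy $|J|=1$ and $\|f\|>1$. Then for some $\ell\leq4$ there is a fixed point $P$ of $f^\ell$ with
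\[\frac{1}{\ell}\log|\tr Df^\ell(P)|\geq\frac{\lambda(f)}{d}\geq\frac{\log\|f\|}{2d}.\]
\end{proposition}

Fix such an $f$, and list the coefficients of~\eqref{eq:chain} in the order
\begin{equation}\label{eq:word}
\dots,\ C_n,\ B_n,\ C_{n+1},\ B_{n+1},\ \dots.
\end{equation}
Call a term \emph{small} if it is not a unit. Since $\lambda(f)>0$ and $|J|=1$, some $B_n$ is small and some $C_n$ is small. Call $e\in\ZZ$ a \emph{break} if $B_e$ is small and the next small term in~\eqref{eq:word} is a $C$. The set of breaks is non-empty and $k$-periodic. If $b<e$ are consecutive breaks, then the small terms from $C_{b+1}$ to $B_e$ consist of some $C$'s followed by some $B$'s, with at least one of each. Writing $m=m(e)$ for the index of the last of these $C$'s, we have $b<m\leq e\leq b+k$ and
\begin{equation}\label{eq:block}
|B_n|=1\ \ (b<n<m),\qquad |C_m|<1,\qquad |C_n|=1\ \ (m<n\leq e),\qquad |B_e|<1.
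\end{equation}

Choose positive real numbers $\beta_n$ with $\beta_n=|B_n/C_n|\,\beta_{n-1}$. This sequence is $k$-periodic, because $|J|=1$. Shifting the indices replaces $f$ by a conjugate with the same $\|f\|$ and $\lambda(f)$, so we may assume that $0$ is a break at which $\beta$ is least among breaks. After scaling, then,
\begin{equation}\label{eq:weakest}
\beta_0=1,\qquad\text{and}\qquad\beta_e\geq1\text{ for every break }e.
\end{equation}

We identify each element of the residue field with its residue class, an open unit disk in $\Ocal$. If $U$ and $W$ are residue classes, a function on $U\times W$ is \emph{integral} if it is given by a series in $\Ocal[[u-u_0,w-w_0]]$ for one, and hence every, point $(u_0,w_0)\in U\times W$. A series with bounded coefficients is integral precisely when its values lie in $\Ocal$. An integral function is $1$-Lipschitz, and takes values in a single residue class. If $F$ is integral on $U\times Z$, with values in $W$, and $\partial F/\partial z$ is a unit at some point, then formal inversion solves $F(u,z)=w$ by an integral function $z:U\times W\to Z$.

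\begin{definition}
A \emph{branch at $n\geq1$ over $U\times W$} is an integral function $\xi$ on $U\times W$ such that
\[X_n(u,\xi(u,w))=w,\]
and such that $\phi(u,w)=X_{n-1}(u,\xi(u,w))$ is integral. Its \emph{width} is the Lipschitz constant of $\xi$ in the variable $w$. The branch has \emph{type} $(Y,W)$ if $\phi$ takes values in the class $Y$, and $|\partial\phi/\partial w|<1$ everywhere. A \emph{refinement} of $\xi$ is a branch, at any index, of the form $\xi(u,z(u,w'))$ with $z:U\times W'\to W$ integral.
\end{definition}

A refinement of $\xi$ takes values in the same class as $\xi$, and has no greater width. We write partial derivatives as subscripts.

\begin{lemma}\label{lem:area}
For any branch at $n$ we have $|\phi(u,w)-\phi(u',w)|\leq|u-u'|/\beta_{n-1}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:chain}, we have $dX_j\wedge dX_{j+1}=(C_j/B_j)\,dX_{j-1}\wedge dX_j$. Applying this for $1\leq j<n$ and pulling back to $U\times W$ gives $|\phi_u|=|\xi_w|/\beta_{n-1}\leq1/\beta_{n-1}$.

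Since $X_0$ is a polynomial in $X_{n-1}$ and $X_n$, the map $u\mapsto\phi(u,w)$ has a polynomial left inverse. So $u\mapsto\phi(u,w)-\phi(u',w)$ has just one zero in $U$, and that zero is simple. By the theory of Newton polygons, its absolute value is $|\phi_u(u',w)|\,|u-u'|$.
\end{proof}

We carry a branch from one break to the next in two steps. Let $0\leq b<e$ be consecutive breaks, and let $m=m(e)$. By~\eqref{eq:block}, the functions $X_b,\dots,X_m$ are polynomials over $\Ocal$ in $X_b$ and $X_{b+1}$. Write
\[X_m=G_b(X_b,X_{b+1}).\]
As a polynomial in $z$, $G_b(y,z)$ has degree $d_{b+1}\cdots d_{m-1}$ (which is $1$ if $m=b+1$), and its leading coefficient lies in $\Ocal^*$.

\begin{lemma}\label{lem:up}
Suppose that $\widetilde{G}_b(Y,Z)=A$, and that $\partial\widetilde{G}_b/\partial z$ does not vanish at $(Y,Z)$. Then every branch at $b+1$ over $U\times Z$, of type $(Y,Z)$, has a refinement at $m$ over $U\times A$.
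\end{lemma}

\begin{proof}
Along the branch, $X_m=G_b(\phi(u,z),z)$. This is integral with values in $A$, and its derivative in $z$ is a unit because $|\phi_z|<1$. We may therefore solve $X_m=w$ for $z$. The function $X_{m-1}$ is integral on the result, being a polynomial over $\Ocal$ in $\phi$ and $z$.
\end{proof}

For the second step we run the recurrence backwards from $e$. Since $C_{m+1},\dots,C_e$ are units, there are polynomials $S$ and $Q$ over $\Ocal$ with
\begin{equation}\label{eq:backward}
X_m=S(X_e,B_eX_{e+1}),\qquad C_mX_{m-1}=Q(X_e,B_eX_{e+1}).
\end{equation}
Here $Q(y,0)$ has degree $D=d_m\cdots d_e\leq d$, and its leading coefficient is a unit. An \emph{exit} at $e$ is a pair of residue classes $(A,Y)$ with $\widetilde{Q}(Y,0)=0$ and $\widetilde{S}(Y,0)=A$.

\begin{lemma}\label{lem:exits}
There are two exits at $e$ with different first coordinates.
\end{lemma}

\begin{proof}
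Reduce the equations~\eqref{eq:chain} for $m\leq n\leq e$. As $C_m$ and $B_e$ are small, this gives a system in unknowns $\alpha_m,\dots,\alpha_e$ over the residue field, and each solution yields an exit $(\alpha_m,\alpha_e)$.

Let $r\geq m$ be least with $B_r$ small. The equations with $n\leq r$ involve only $\alpha_m,\dots,\alpha_r$, and they can be solved whenever $\alpha_m$ is a root of $\widetilde{P}_{m,r}$. The inner coefficients are units, and if $r=m$ then $\widetilde{q}_m\neq X^{d_m}$ by~\eqref{eq:tight}. So Lemma~\ref{lem:tworoots} gives two such roots. Once $\alpha_r$ is fixed, the equations with $r<n\leq e$ have the form~\eqref{eq:monic}, and so they too can be solved.
\end{proof}

The next lemma is where the choice~\eqref{eq:weakest} is used.

\begin{lemma}\label{lem:down}
Let $(A,Y)$ be an exit at $e$, let $W_1\neq W_2$ be residue classes, and let $\xi$ be a branch at $m$ over $U\times A$. Then $\xi$ has a refinement $\xi'$ at $e+1$, of type $(Y,W_1)$ or $(Y,W_2)$, such that
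\[\operatorname{width}(\xi')\leq|B_m\cdots B_e|^{1/d}\operatorname{width}(\xi),\]
and such that the associated function $\phi'$ takes values in a disk of radius less than $1$.
\end{lemma}

\begin{proof}
Regard each $X_n$ as a function of $(u,z)\in U\times A$, by way of $(X_{m-1},X_m)=(\phi(u,z),z)$, and fix $u_0\in U$. The function
\[y\mapsto Q(y,0)-C_m\phi(u_0,S(y,0))\]
on $Y$ is a power series over $\Ocal$ with reduction $\widetilde{Q}(y,0)$. By the Weierstrass preparation theorem it has a zero $y_0\in Y$. Put $z_0=S(y_0,0)\in A$. By~\eqref{eq:backward}, the point of the plane at which $(X_e,X_{e+1})=(y_0,0)$ has $(X_{m-1},X_m)=(\phi(u_0,z_0),z_0)$. In other words,
\[X_e(u_0,z_0)=y_0,\qquad X_{e+1}(u_0,z_0)=0.\]

We first find a disk about $z_0$ which $X_{e+1}(u_0,\cdot)$ maps onto $\Ocal$. Set $\kappa_{m-2}=\kappa_{m-1}=1$ and $\kappa_n=B_n\kappa_{n-1}^{d_n}$ for $n\geq m$, and let $M_n=\kappa_nX_{n+1}$. For $n\geq m$ we have
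\[M_n=\kappa_{n-1}^{d_n}q_n(M_{n-1}/\kappa_{n-1})-C_n\kappa_{n-1}^{d_n}\kappa_{n-2}^{-1}M_{n-2}.\]
By induction, $M_e$ is a polynomial over $\Ocal$ in $C_mX_{m-1}$ and $X_m$, monic of degree $D$ in $X_m$. Since $C_m$ is small, the expansion $X_{e+1}(u_0,z)=\sum_{i\geq1}\gamma_i(z-z_0)^i$ therefore satisfies
\[|\gamma_i|\leq|\gamma_D|=|\kappa_e|^{-1}\qquad\text{for all }i.\]
Choose $t\in K$ with $|t|=\min_{1\leq i\leq D}|\gamma_i|^{-1/i}$. Then
\begin{equation}\label{eq:radius}
|t|\leq|\kappa_e|^{1/D}=\prod_{n=m}^e|B_n|^{1/(d_m\cdots d_n)}\leq|B_m\cdots B_e|^{1/d}<1,
\end{equation}
and $|\gamma_it^i|\leq|t|^{i-D}$ for $i>D$. It follows that $X_{e+1}(u_0,z_0+t\zeta)$ is a power series over $\Ocal$, convergent for $\zeta\in\Ocal$, whose reduction is a polynomial $\widetilde{F}(\zeta)$ of degree between $1$ and $D$.

Let $E=z_0+t\Ocal$. On $\{u_0\}\times E$, both $X_{m-1}$ and $X_{e+1}$ take values in $\Ocal$. So do $X_m,\dots,X_e$, since otherwise~\eqref{eq:chain} would fail at an index where $|X_n|$ is largest.

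We now let $u$ vary. For $(u,z)\in U\times E$, write $\Delta_n=X_n(u,z)-X_n(u_0,z)$. We claim that
\begin{equation}\label{eq:variation}
|\Delta_{n+1}|\leq|u-u_0|/\beta_n<1\qquad(m\leq n\leq e).
\end{equation}
The second inequality holds because $\beta_m\geq\beta_{m+1}\geq\cdots\geq\beta_e\geq1$, by~\eqref{eq:block} and~\eqref{eq:weakest}. As $\Delta_m=0$, we have $|\Delta_{m+1}|=|C_m/B_m|\,|\Delta_{m-1}|$, and so the case $n=m$ follows from Lemma~\ref{lem:area}. For $n>m$, induction shows that both values of $X_n$ lie in $\Ocal$, where $q_n$ is $1$-Lipschitz. Hence
\[|B_n\Delta_{n+1}|\leq\max\{|\Delta_n|,|\Delta_{n-1}|\}\leq|u-u_0|/\beta_{n-1},\]
and~\eqref{eq:variation} follows from $\beta_n=|B_n|\beta_{n-1}$. Thus on $U\times E$ the functions $X_m,\dots,X_{e+1}$ take values in $\Ocal$, and their reductions do not depend on $u$.

By~\eqref{eq:backward}, we have $|Q(X_e,0)|\leq\eta$ on $U\times E$, where $\eta=\max\{|B_e|,|C_m|\}<1$. So $X_e$ is everywhere within $\eta^{1/D}$ of one of the finitely many roots of $Q(y,0)$. The image of the closed disk $E$ under $X_e(u_0,\cdot)$ is a point or a closed disk. It contains $y_0$ and meets only finitely many residue classes, so it lies in $Y$. Therefore $X_e(U\times E)\subseteq Y$. Being within $\eta^{1/D}$ of a finite subset of $Y$, this image lies in a disk of radius less than $1$.

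Finally, Lemma~\ref{lem:simple} gives a class $V$ which is a simple $\widetilde{F}$-preimage of some $W\in\{W_1,W_2\}$. The function $X_{e+1}(u,z_0+t\zeta)$ is integral on $U\times V$, with values in $W$, and its derivative in $\zeta$ is a unit when $u=u_0$. Solve $X_{e+1}=w$ by an integral function $\zeta(u,w)$, and put
\[\xi'(u,w)=\xi(u,z_0+t\zeta(u,w)).\]
The bound on the width follows from~\eqref{eq:radius}. The function $\phi'=X_e$ takes values in a disk in $Y$ of some radius $\theta<1$, so it is integral and $\theta$-Lipschitz. In particular, $\xi'$ has type $(Y,W)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
All of the following choices are to be made $k$-periodically. For each break $e$, choose exits $(A_e^1,Y_e^1)$ and $(A_e^2,Y_e^2)$ with $A_e^1\neq A_e^2$, by Lemma~\ref{lem:exits}. For consecutive breaks $b<e$, and for each $Y\in\{Y_b^1,Y_b^2\}$, use Lemma~\ref{lem:simple} to choose two simple roots $Z$ of
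\[\big(\widetilde{G}_b(Y,z)-A_e^1\big)\big(\widetilde{G}_b(Y,z)-A_e^2\big).\]
Let $\Sigma_b$ be the set of the pairs $(Y,Z)$ so obtained. It has at most four elements.

By Lemma~\ref{lem:up}, a branch at $b+1$ with type in $\Sigma_b$ refines to a branch at $m(e)$ over $U\times A_e^i$, for some $i$. We then apply Lemma~\ref{lem:down}, taking for $W_1,W_2$ the two classes paired with $Y_e^i$ in $\Sigma_e$, and obtain a branch at $e+1$ with type in $\Sigma_e$.

Given $(Y,Z)\in\Sigma_0$, start from the branch $\xi(u,w)=w$ at $1$ over $Y\times Z$. It has $\phi(u,w)=u$, and hence type $(Y,Z)$. Passing through the breaks in $(0,k]$, we arrive at a branch at $k+1$ with values in $Z$, and with type in $\Sigma_k=\Sigma_0$. By~\eqref{eq:block}, every small $B_n$ with $0<n\leq k$ contributes to the bound on its width, which is therefore at most $\exp(-\lambda(f)/d)$.

This construction defines a map $\Sigma_0\to\Sigma_0$, which has a cycle $(Y_j,Z_j)$, $j\in\ZZ/\ell\ZZ$, with $\ell\leq4$. We thus have integral functions
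\[\xi_j:Y_j\times Z_{j+1}\to Z_j,\qquad\phi_j:Y_j\times Z_{j+1}\to Y_{j+1}\]
satisfying
\begin{equation}\label{eq:crossed}
f(u,\xi_j(u,w))=(\phi_j(u,w),w).
\end{equation}
For some $\theta<1$, each $\phi_j$ is $\theta$-Lipschitz, and each $\xi_j$ is $\theta$-Lipschitz in $w$. Define a self-map $\Psi:(\mathbf{y},\mathbf{z})\mapsto(\mathbf{y}',\mathbf{z}')$ of the complete metric space $\prod_jY_j\times Z_j$ by
\[y'_{j+1}=\phi_j(y_j,z_{j+1}),\qquad z'_j=\xi_j(y_j,z_{j+1}).\]
In the sup norm, the differences between two points and between their images satisfy
\[\|\Delta\mathbf{y}'\|\leq\theta\max\{\|\Delta\mathbf{y}\|,\|\Delta\mathbf{z}\|\},\qquad\|\Delta\mathbf{z}'\|\leq\max\{\|\Delta\mathbf{y}\|,\theta\|\Delta\mathbf{z}\|\}.\]
So $\Psi^2$ is a contraction, and its unique fixed point is fixed by $\Psi$. By~\eqref{eq:crossed}, this fixed point satisfies $f(y_j,z_j)=(y_{j+1},z_{j+1})$ for all $j$.

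Differentiating~\eqref{eq:crossed}, and suppressing the index $j$ on the right, we have
\[Df(y_j,z_j)=\frac{1}{\xi_w}\begin{pmatrix}\phi_u\xi_w-\phi_w\xi_u&\phi_w\\-\xi_u&1\end{pmatrix}.\]
The matrix displayed has entries in $\Ocal$, and its reduction has the form $\left(\begin{smallmatrix}0&0\\ *&1\end{smallmatrix}\right)$. A product of such matrices has a reduction of the same form, and hence has unit trace. Since each $|\xi_w|$ is at most $\exp(-\lambda(f)/d)$, we conclude that $\log|\tr Df^\ell(y_0,z_0)|\geq\ell\lambda(f)/d$. The remaining inequality is part of Lemma~\ref{lem:rescale}.
\end{proof}

\begin{remark}
If the $c_{ij}$ lie in $\Ocal$ and the $a_i$ in $\Ocal^*$, then all multipliers of $f$ are units. Proposition~\ref{prop:local} gives the converse, and shows that it is enough to examine the cycles of period at most four.
\end{remark}

\section{Global heights}\label{sec:global}

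The field $K$ in Section~\ref{sec:local} was restricted only by its residue characteristic. We may therefore apply Proposition~\ref{prop:local} to the generic point of $\Hd$, at each of its places in turn.

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Let $R=\ZZ[1/d!][a_i^{\pm1},c_{ij}]$, and let $R_0$ be the $\ZZ[1/d!]$-subalgebra generated by $J^{\pm1}$ and the coefficients of $T_1,\dots,T_4$. As $R$ is finitely generated, it suffices to show that it is integral over $R_0$.

Suppose that $x\in R$ is not. Then $x^{-1}$ is not a unit in the Noetherian domain $R_0[x^{-1}]$, and so lies in some prime ideal. The fraction field $L$ of $R$ is finitely generated, so the localization at this prime is dominated by a discrete valuation ring of $L$ (see~\cite[Tag~00PH]{stacks}). For the corresponding absolute value we have $|x|>1$, while $|\cdot|\leq1$ on $R_0$. Extend it to a complete, algebraically closed field $K\supseteq L$, and let $f\in\Hd(K)$ be the tautological point.

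Since $d!$ and $J$ are units in $R_0$, the residue characteristic of $K$ is $0$ or greater than $d$, and $|J|=1$. The polynomials $T_1,\dots,T_4$ are monic over $\Ocal$, so their roots lie in $\Ocal$. Proposition~\ref{prop:local} now forces $\|f\|=1$. The $a_i$ then lie in $\Ocal$ and have a unit as their product, so they are units. Hence $R\subseteq\Ocal$, contradicting $|x|>1$.

For the heights, recall that the height of a polynomial expression, or of a root of a monic polynomial, is bounded linearly in terms of the heights of its arguments, or of its coefficients. We have just shown that each $a_i$ and $c_{ij}$ is a root of a fixed monic polynomial over $R_0$. The coefficients of $T_1,\dots,T_4$ are fixed polynomials in the eigenvalues at the fixed points of $f,\dots,f^4$, each of which has height at most $4h_{\mathrm{Mult}}(f)$. Also $h(J^{-1})=h(J)\leq2h_{\mathrm{Mult}}(f)$, since $J$ is the product of the multipliers at a fixed point. This gives the lower bound on $h_{\mathrm{Mult}}(f)$. For the upper bound, a multiplier of period $\ell$ is a root of $X^2-\tau X+J^\ell$, where $\tau$ is a root of the monic polynomial $T_\ell$ over $\ZZ[a_i,c_{ij}]$. The constants depend only on $\mathbf{d}$, for which there are finitely many choices once $d$ is given.
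\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:four}]
The $T_\ell$ are invariant under conjugation, so we need only count maps of the form~\eqref{eq:normal}. The degree of $T_1$ is $d$, which leaves finitely many multidegrees, and Lemma~\ref{lem:jacobian} leaves at most $d-1$ values of $J$. For each of these choices, $f$ lies in one fibre of the finite morphism in Theorem~\ref{th:finite}. The fibres of a finite morphism of affine schemes have bounded cardinality.
\end{proof}

\section{Lyapunov exponents}\label{sec:lyapunov}

We now work over $\CC$, still in the coordinates of Lemma~\ref{lem:rescale}. We recall from~\cite{bs1,bs3} that $d^{-n}\log^+\|f^{\pm n}(\cdot)\|$ converges locally uniformly on $\CC^2$ to a function $G^\pm$, and that $\mu=dd^cG^-\wedge dd^cG^+$ is an ergodic invariant probability measure, supported on the set of bounded orbits. The Lyapunov exponent is
\[\chi(f)=\lim_{L\to\infty}\int\psi_L\,d\mu\geq\log d,\qquad\text{where}\quad\psi_L=\frac1L\log\|Df^L\|.\]

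We begin with some elementary estimates. By~\eqref{eq:tight}, we have $|q_n(x)-x^{d_n}|\leq M^{d_n}/12$ whenever $M\geq\max\{4,|x|\}$. It follows from~\eqref{eq:chain} that
\begin{align}
|B_nX_{n+1}|&\geq\tfrac12|X_n|^{d_n}\geq2|X_n| &&\text{if }|X_n|\geq\max\{4,|X_{n-1}|\},\label{eq:escape}\\
|B_nX_{n+1}|&\leq2M^{d_n} &&\text{if }M\geq\max\{4,|X_{n-1}|,|X_n|\}.\label{eq:growth}
\end{align}
The same holds with time reversed and $C_n$ in place of $B_n$. From~\eqref{eq:escape} and its reversal we see that bounded orbits have $|X_n|\leq4$ for all $n$. Applying~\eqref{eq:escape} at an index where $|X_n|$ is largest also gives
\begin{equation}\label{eq:maximum}
|X_n|\leq\max\{4,|X_i|,|X_j|\}\qquad(i\leq n\leq j).
\end{equation}
For $i\leq j$, let $g_{i,j}$ be the function obtained by applying $t\mapsto t^{d_n}/|B_n|$ successively for $n=i,\dots,j-1$. By induction,~\eqref{eq:escape} and~\eqref{eq:growth} yield
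\begin{align}
|X_j|&\geq2g_{i,j}(|X_i|/2)&&\text{if }|X_i|\geq\max\{4,|X_{i-1}|\},\label{eq:lower}\\
|X_j|&\leq\tfrac12g_{i,j}(8)&&\text{if }|X_{i-1}|,|X_i|\leq4.\label{eq:upper}
\end{align}

For $|u|=4$, let $F_{n,u}(z)=X_{nk+1}(u,z)$. This polynomial has degree $d^n$, and its leading coefficient is independent of $u$ and of modulus at least $1$. Let $N_{n,u}(t)$ be the number of its critical points, counted with multiplicity, at which $|F_{n,u}|\geq t$. The next lemma is a variant of the argument by which Bedford and Smillie~\cite{bs3} prove that $\chi(f)\geq\log d$.

\begin{lemma}\label{lem:critical}
We have
\[\chi(f)\geq\log d+\limsup_{n\to\infty}\frac{1}{nd^n}\inf_{|u|=4}\int_4^\infty N_{n,u}(t)\frac{dt}{t}.\]
\end{lemma}

\begin{proof}
The map $(X_0,X_{nk+1}):\CC^2\to\CC^2$ is finite, of degree $d^n$. Let $\nu_n$ be $d^{-n}$ times the pull-back of the Haar probability measure on the torus $|u|=|w|=4$. Writing $v_i=\log\max\{4,|X_i|\}$, we have
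\[f^j_*\nu_n=dd^c\left(d^{-j}v_{-jk}\right)\wedge dd^c\left(d^{-(n-j)}v_{(n-j)k+1}\right)\qquad(0\leq j\leq n).\]
By~\eqref{eq:maximum}, these measures are supported in the bidisk $|X_0|,|X_1|\leq4$. Again by~\eqref{eq:maximum}, on any compact set $v_{jk+1}$ and $v_{-jk}$ differ from $\log^+\|f^j(\cdot)\|$ and $\log^+\|f^{-j}(\cdot)\|$, respectively, by amounts bounded independently of $j$. So the two potentials converge locally uniformly to $G^-$ and $G^+$ as $j$ and $n-j$ tend to infinity. The wedge product is continuous under such limits~\cite{bt}, and hence $\frac1n\sum_{j<n}f^j_*\nu_n\to\mu$.

For fixed $L$, the chain rule gives $\log\|Df^n\|\leq\sum_{j<n}\psi_L\circ f^j+O(1)$ on the support of $\nu_n$, uniformly in $n$. Letting $n$ and then $L$ tend to infinity, we obtain
\begin{equation}\label{eq:semicontinuity}
\limsup_{n\to\infty}\frac1n\int\log\|Df^n\|\,d\nu_n\leq\chi(f).
\end{equation}

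Now, $F_{n,u}'$ is an entry of $Df^n$. For any polynomial $F$ of degree $D$ with leading coefficient $\gamma$, we have
\[\prod_{F(z)=w}|F'(z)|=D^D|\gamma|\prod_{F'(z)=0}|F(z)-w|.\]
Take $F=F_{n,u}$. By Jensen's formula, the average over $|w|=4$ of the logarithm of the right side is at least
\[nd^n\log d+\sum_{F'(z)=0}\log^+\frac{|F(z)|}{4}=nd^n\log d+\int_4^\infty N_{n,u}(t)\frac{dt}{t}.\]
Dividing by $nd^n$, averaging over $u$, and using~\eqref{eq:semicontinuity} proves the lemma.
\end{proof}

We next show that one large critical value of $P_{m,r}$ produces many large critical values of $F_{n,u}$.

\begin{lemma}\label{lem:many}
Let $1\leq m\leq k$ and $m\leq r<m+k$, and let $32|B_r|\leq\sigma\leq1$. Suppose that $P_{m,r}$ has a critical value of modulus at least $\sigma$, and that
\begin{equation}\label{eq:approx}
|B_rX_{r+1}-P_{m,r}(X_m)|\leq\sigma/2\qquad\text{wherever }|X_{m-1}|,|X_m|\leq4.
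\end{equation}
Then
\[\chi(f)\geq\log d+\frac1d\log\frac{\sigma}{32|B_r|}.\]
\end{lemma}

\begin{proof}
By the Riemann--Hurwitz formula, if $F$ is a non-constant polynomial then the number of components of $\{|F|<t\}$ is one more than the number of critical points at which $|F|\geq t$.

Fix $n\geq2$ and $|u|=4$, and regard each $X_i$ as a polynomial in $z=X_1$ by setting $X_0=u$. Write $P=P_{m,r}$ and $T=\sigma/(2|B_r|)\geq16$. For $0\leq j\leq n-2$, put $m_j=m+jk$ and $r_j=r+jk$, and let
\[V_j=\{z\in\CC:|P(X_{m_j}(z))|<\sigma\}.\]
If $x$ is a critical point of $P$ with $|P(x)|\geq\sigma$, then the derivative of $P\circ X_{m_j}$ is divisible by $X_{m_j}-x$. Hence $V_j$ has at least $1+\deg X_{m_j}$ components.

By~\eqref{eq:escape}, we have $|P|\geq8$ outside the disk of radius $4$. On the closure of $V_j$ we thus have $|X_{m_j}|\leq4$, and then $|X_{m_j-1}|\leq4$ by~\eqref{eq:maximum}. So~\eqref{eq:approx}, shifted by $jk$, applies there. It shows that $|X_{r_j+1}|\geq T$ on $\partial V_j$ and, by Rouch\'e's theorem, that $X_{r_j+1}$ has a zero in every component of $V_j$.

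Write $g_j=g_{r_j+1,nk+1}$. By~\eqref{eq:maximum},~\eqref{eq:lower}, and~\eqref{eq:upper}, we have $|F_{n,u}|<g_j(8)$ at these zeros, while $|F_{n,u}|>g_j(T/2)$ on $\partial V_j$. So for $t$ in the interval $I_j=[g_j(8),g_j(T/2)]$, the set $\{|F_{n,u}|<t\}$ meets every component of $V_j$ and avoids $\partial V_j$. It therefore has at least as many components as $V_j$, and $N_{n,u}(t)\geq\deg X_{m_j}=d_1\cdots d_{m_j-1}$. As $g_j$ is a monomial of degree $d_{r_j+1}\cdots d_{nk}$, we get
\[\int_{I_j}N_{n,u}(t)\frac{dt}{t}\geq\frac{d^n}{d_m\cdots d_r}\log\frac{T}{16}\geq d^{n-1}\log\frac{T}{16}.\]

Finally, $g_j=g_{j+1}\circ g_{r_j+1,r_{j+1}+1}$, and $g_{r_j+1,r_{j+1}+1}(8)\geq1/|B_r|>T/2$. Thus $I_j$ lies to the right of $I_{j+1}$, and the $n-1$ intervals $I_j\subseteq[4,\infty)$ are disjoint. The claim follows from Lemma~\ref{lem:critical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lyapunov}]
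By Lemma~\ref{lem:rescale}, we may replace $\log\|f\|$ by $\lambda=\lambda(f)$. On the bidisk of radius $4$, the derivative of $(X_{n-1},X_n)\mapsto(X_n,X_{n+1})$ has norm $O(1/|B_n|)$, with a constant depending only on $d$. So $\chi(f)\leq\lambda+O(1)$, which is the upper bound.

Suppose that the lower bound fails. Since $\chi(f)\geq\log d$, there is then a sequence in $\Hd(\CC)$ along which $\lambda\to\infty$ and $\chi(f)=o(\lambda)$. As $\log|J|\leq2\chi(f)$, we have
\[\log|B_1\cdots B_k|=-\lambda,\qquad\log|C_1\cdots C_k|\leq-\lambda+o(\lambda).\]
Pass to a subsequence along which every $\lambda^{-1}\log|B_n|$ and every $\lambda^{-1}\log|C_n|$ converges in $[-\infty,0]$, and now call a term of~\eqref{eq:word} \emph{small} if its limit is negative. Some $B$ and some $C$ are small. So there is a small $C_m$, with $1\leq m\leq k$, such that the next small term is some $B_r$, with $m\leq r<m+k$.

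For some $\epsilon>0$ we eventually have $|C_m|,|B_r|\leq\exp(-\epsilon\lambda)$, whereas the inner coefficients of $P_{m,r}$ have modulus $\exp(-o(\lambda))$. If $r=m$, then~\eqref{eq:tight} gives $\|q_m(X)-X^{d_m}\|=1$. By Lemma~\ref{lem:nullstellensatz}, $P_{m,r}$ has a critical value of modulus at least $\sigma$, where $\sigma\leq 1$ and $\sigma=\exp(-o(\lambda))$.

Now $B_rX_{r+1}$ is a fixed polynomial in $X_m$, $C_mX_{m-1}$, the coefficients of the $q_n$, and the inner coefficients and their inverses. It becomes $P_{m,r}(X_m)$ when $C_mX_{m-1}$ is set to zero. So the left side of~\eqref{eq:approx} is at most $|C_m|\exp(o(\lambda))$, and the hypotheses of Lemma~\ref{lem:many} eventually hold. That lemma gives $\chi(f)\geq\epsilon\lambda/d-o(\lambda)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:compact}]
Bedford and Smillie~\cite{bs6} prove that, when $|J|\leq1$, the Julia set is connected if and only if $\chi(f)=\log d$. Applying this to $f$ or to $f^{-1}$, and using $\chi(f^{-1})=\chi(f)-\log|J|$, we see that in general connectedness is equivalent to $\chi(f)=\log d+\log^+|J|$. This is a closed condition, since $\chi$ is continuous on $\Hd(\CC)$ by a theorem of Dujardin~\cite{dujardin}. On the set in question, Theorem~\ref{th:lyapunov} bounds the $|c_{ij}|$ and $|a_i|$ from above. The $|a_i|$ are then also bounded away from $0$, because their product is.
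\end{proof}

It remains to pass from multipliers to $\chi$. Bedford, Lyubich, and Smillie~\cite{bls} prove that there are $d^n-o(d^n)$ saddle points of exact period $n$, that they equidistribute to $\mu$, and that the average over them of $\chi(P)=\frac1n\log|\alpha(P)|$ tends to $\chi(f)$, where $\alpha(P)$ is the unstable multiplier. Let $E_n(g)$ be the multiset of all $2d^n$ eigenvalues of $Dg^n$ at the fixed points of $g^n$. The following lemma is essentially contained in~\cite[\S2]{cd}.

\begin{lemma}\label{lem:sameexponent}
Let $f$ and $g$ be loxodromic, of dynamical degree $d$. Suppose that, for some $\epsilon>0$ and infinitely many $n$, the multisets $\Lambda_n(f)$ and $E_n(g)$ have at least $\epsilon d^n$ elements in common. Then $\chi(f)=\chi(g)$.
\end{lemma}

\begin{proof}
For any $L$, the exponent $\chi(P)$ is at most the average of $\psi_L$ over the cycle of $P$. By convexity and equidistribution, the average of $\max\{0,\chi(P)-\chi(f)\}$ over the saddles of period $n$ is therefore at most
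\[\int\max\{0,\psi_L-\chi(f)\}\,d\mu+o(1).\]
The integral tends to $0$ as $L\to\infty$, by the subadditive ergodic theorem. Since the average of $\chi(P)-\chi(f)$ tends to $0$, so does that of $|\chi(P)-\chi(f)|$.

Fix $\eta>0$. We have shown that all but $o(d^n)$ of the $\alpha\in\Lambda_n(f)$ have $\frac1n\log|\alpha|$ within $\eta$ of $\chi(f)$. Likewise, all but $o(d^n)$ of the $\alpha\in E_n(g)$ with $|\alpha|>1$ have $\frac1n\log|\alpha|$ within $\eta$ of $\chi(g)$. For suitable large $n$ some $\alpha$ satisfies both conditions, and so $|\chi(f)-\chi(g)|\leq2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
Consider a stable family over an irreducible variety $V$, and let $f$ be the member in the definition. The continuations of one of its persistent saddles form a connected, finite, unramified cover of $V$, which is again an algebraic variety. The reciprocal of the unstable multiplier is a bounded holomorphic function on this cover, and so is constant. Continuing the saddles along a path from $f$ to any other member $g$, we find that Lemma~\ref{lem:sameexponent} applies. Hence $\chi$ is constant on $V$. By Theorem~\ref{th:lyapunov}, the regular functions $a_i$ and $c_{ij}$ are bounded on $V$, and so they are constant.

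For the second claim, fix $f$. The growth of $\#\Lambda_n(f)$ determines $d$, leaving finitely many multidegrees $\mathbf{d}$. For each of these, any $g\in\Hd(\CC)$ with the same $\Lambda_n$ as $f$ lies in
\[V=\{g\in\Hd(\CC):\Lambda_n(f)\subseteq E_n(g)\text{ for all }n\}.\]
The $n$th condition says that a fixed polynomial divides $\prod_{\alpha\in E_n(g)}(t-\alpha)$, whose coefficients are regular functions of $g$. So $V$ is Zariski closed. By Lemma~\ref{lem:sameexponent}, $\chi$ is constant on $V$, and as above each irreducible component of $V$ is a point.
\end{proof}

\end{document}
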